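\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle#1\rangle}

\begin{document}
\title{Global well-posedness at the critical regularity for the cubic fourth-order Schr\"odinger equation on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cubic fourth-order Schr\"odinger equation on $\R^3$, focusing or defocusing, is globally well-posed for arbitrarily large data in the scaling-critical space $H^{-1/2}$. No symmetry or decay is assumed. For $s>-1/2$ the $H^s$ norm grows at most like a power of $\log t$. The main step is an almost conservation law for the mass that holds for a time exponential in the frequency cutoff. It comes from an induction in which the time integrability of the solution improves as the space-time frequency increases.
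\end{abstract}

\section{Introduction}

We study the large data Cauchy problem
\begin{equation}\label{nls}
\left\{\begin{array}{l}
iu_t+\Delta^2u+\gamma\Delta u=\kappa|u|^2u,\quad (t,x)\in\R\times\R^3,\\
u(0,x)=u_0(x),
\end{array}\right.
\end{equation}
where $\gamma\in\R$ and $\kappa=\pm1$. The sign $\kappa=1$ is focusing. Karpman \cite{Ka} and Karpman and Shagalov \cite{KS} introduced this equation to describe the effect of fourth-order dispersion on laser beams in a Kerr medium.

Ben-Artzi, Koch and Saut \cite{BKS} proved dispersive estimates for the linear equation, and Pausader \cite{Pa} proved global well-posedness in $H^2$ for the defocusing cubic equation in dimensions up to eight. In dimension three the equation is mass-subcritical, so conservation of $\norm{u}_{L^2}$ gives global solutions in $H^s$ for $s\ge0$; see Dinh \cite{Di}. The large data global results below $L^2$ that we know of are one-dimensional. On the line Seong \cite{Se} reached $s\ge-1/2$, which is one derivative above the scaling exponent there. Oh and Wang \cite{OW} treated the renormalized equation on the circle, and Brun, Li, Liu and Zine \cite{BLLZ} treated general orders of dispersion. For \eqref{nls} we are not aware of a large data global result for any $s<0$.

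Our aim is to cover the whole range allowed by scaling, including its endpoint. If $u$ solves \eqref{nls}, then $u^\nu(t,x)=\nu^{-2}u(\nu^{-4}t,\nu^{-1}x)$ solves \eqref{nls} with $\gamma\nu^{-2}$ in place of $\gamma$, and
\begin{equation}\label{scale}
\norm{u_0^\nu}_{H^s}^2=\nu^{-1}\int\jb{\xi/\nu}^{2s}|\widehat{u_0}(\xi)|^2d\xi .
\end{equation}
The critical exponent is thus $s=-1/2$. For $u_0\in H^{-1/2}$ the norm $\norm{u_0^\nu}_{H^{-1/2}}$ tends to zero as $\nu\to\infty$, but at no definite rate. As in \cite{CG} for the Kawahara equation, we handle the lack of exact invariance by proving estimates uniform in the lower order coefficient. The spaces $S^s$ in the next statement are defined in \eqref{defS}.

\begin{theorem}\label{gwp}
Let $\gamma\in\R$, $\kappa=\pm1$ and $s\ge-1/2$. For every $u_0\in H^s(\R^3)$ the problem \eqref{nls} has a unique solution $u\in C(\R;H^s)$ that belongs to $S^s(J)$ for every compact interval $J$. The map $u_0\mapsto u$ is locally Lipschitz from $H^s$ to $C(J;H^s)$. If $u_0\in\dot H^{-1/2}$, then $u\in C(\R;\dot H^{-1/2})$.
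\end{theorem}

\begin{theorem}\label{growth}
If $s>-1/2$, the solution satisfies
\[
\norm{u(t)}_{H^s}\le C\big(\log(2+|t|)\big)^{\beta},\qquad
\beta=\frac{|s|}{1+2s}\ \text{ if }s\le0,\qquad \beta=3s\ \text{ if }s\ge0,
\]
where $C$ depends only on $s$, $\gamma$ and an upper bound for $\norm{u_0}_{H^s}$.
\end{theorem}

The usual tools below a conservation law are Bourgain's Fourier truncation \cite{Bo98} and the I-method \cite{CKSTT}. They gain a power of the cutoff frequency and need some room above scaling. This is also the case for the recent theorem of Su and Zhao \cite{SZ} on the defocusing cubic second-order equation on $\R^3$, which covers all subcritical regularities. At the critical regularity, Dodson \cite{Do2} treated the radial defocusing cubic wave equation, and Chen, Shen, Su, Wu and Zhao \cite{CSSWZ} treated the radial defocusing cubic Schr\"odinger equation.

The paper \cite{CSSWZ} is the closest to ours, and three of our steps have counterparts there. One subtracts a small nonlinear solution, as was also done in \cite{Do2}. One offsets the length of a time interval by very fast decay in frequency. Finally, one selects the cutoff by a pigeonhole argument. In \cite{CSSWZ} the decay comes from a contraction with exponential weights, which uses radial symmetry.

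We obtain the decay in a different way. On an interval of length $e^K$, we show by induction on $n$ that the part of the solution above space-time frequency $n$ is $\ell^q$-summable over unit time intervals, with $q=2K/n^{1/3}$. At $n=K^3$ this is a long-time Strichartz estimate in the spirit of \cite{Do1}. The remaining part may contain solitons, but its time frequency is $O(K^3)$. A free wave of frequency $K$ or more oscillates at the rate $K^4$ or more, so it cannot resonate with this part.

Section 2 contains the local theory, which is routine. The induction is in Section 3, and Theorems \ref{gwp} and \ref{growth} are proved in Section 4. Section 5 shows that the flow map is not $C^3$ when $s<-1/2$.

\medskip\noindent{\bf Notation and Definitions.} Put $F(u)=\kappa|u|^2u$, $\omega(\xi)=|\xi|^4-\gamma|\xi|^2$ and $W(t)=e^{it\omega(D)}$. Unless we are rescaling, we assume $|\gamma|\le1/10$, and constants do not depend on $\gamma$. The letters $\lambda,\nu,K,L,\Lambda,M$ denote numbers in $\{1,2,4,\dots\}$. The spectrum of a function is the support of its Fourier transform.

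Fix an even smooth function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-6/5,6/5]$. For real $n\ge1$ let $P_{\le n}=\chi(|D|/n)$ and $P_{>n}=1-P_{\le n}$. Let $P_1=P_{\le1}$, and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for $\lambda\ge2$. For a compact time interval $J$ and $L\ge2$ define
\begin{equation}\label{defS}
\norm{u}_{S^s_L(J)}=\norm{u}_{L^\infty_tH^s_x}+\Big(\sum_{\lambda\ge L}\lambda^{2s+7/4}\norm{P_\lambda u}^2_{L^2_tL^8_x}\Big)^{1/2},\qquad S^s=S^s_2 .
\end{equation}
Let $\norm{f}_{N^s(J)}$ be the supremum of $|\int_J\int f\bar z|$ over all $z$ with compact spatial spectrum and $\norm{z}_{S^{-s}(J)}\le1$. From now on the time variable comes first in mixed norms, and we drop the subscripts $t,x$.

Bernstein's inequality and duality give
\begin{equation}\label{emb}
\norm{P_{>L/2}z}_{L^2(L^8\cap L^\infty)}\les L^{-1/2}\norm{z}_{S^0_L},\qquad
\norm{P_{>L/2}f}_{N^0}\les L^{-1/2}\norm{f}_{L^2L^1}.
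\end{equation}
If $|J|\le1$ and $L=2$, the projections in \eqref{emb} can be removed. H\"older's inequality gives
\begin{equation}\label{interp}
\norm{f}_{L^3L^4}\le\norm{f}_{L^2L^8}^{2/3}\norm{f}_{L^\infty L^2}^{1/3}.
\end{equation}
Hence $\norm{P_\lambda u}_{L^3L^4}\les_J\lambda^{-1/12}\norm{u}_{S^{-1/2}(J)}$, and $F(u)\in L^1(J;L^{4/3})$ for $u\in S^{-1/2}(J)$. In particular Duhamel's formula makes sense, and it is our definition of a solution.

\section{L.W.P. at $H^{-1/2}$}

\begin{proposition}[Linear estimates]\label{linear}
(a) For $\lambda\ge2$,
\begin{equation}\label{disp}
\norm{W(t)P_\lambda\phi}_{L^8}\les\lambda^{9/4}\jb{\lambda^4t}^{-9/8}\norm{\phi}_{L^{8/7}}.
\end{equation}
(b) If $iu_t+\omega(D)u=f$ on $J=[t_0,t_1]$, then, uniformly in $J$,
\[
\norm{u}_{S^s(J)}\les\norm{u(t_0)}_{H^s}+\norm{f}_{N^s(J)}.
\]
\end{proposition}

\begin{proof}
On the annulus $1/4\le|\xi|\le2$ the phases $|\xi|^4-\gamma\lambda^{-2}|\xi|^2$ have uniformly nondegenerate Hessians. By stationary phase the kernel of $W(t)P_\lambda$ is $O(\lambda^3\jb{\lambda^4t}^{-3/2})$. Interpolation with the $L^2$ bound gives (a), also for a slightly enlarged projection.

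The time integral of the factor in \eqref{disp} is $O(\lambda^{-7/4})$. By Young's inequality the forward and backward Duhamel operators at frequency $\lambda$ therefore map $L^2L^{8/7}$ to $L^2L^8$ with norm $O(\lambda^{-7/4})$. By the $TT^*$ argument,
\[
\norm{W(t)P_\lambda\phi}_{L^2L^8}\les\lambda^{-7/8}\norm{P_\lambda\phi}_{L^2}.
\]
This bounds the free part of $u$. Together with its dual and Minkowski's inequality, it also shows that $z(t)=\int_t^{t_1}W(t-t')g(t')dt'$ satisfies
\[
\norm{z}_{S^{-s}}\les\norm{g}_{L^1H^{-s}},\qquad
\norm{z}_{S^{-s}}^2\les\sum_{\lambda\ge2}\lambda^{-2s-7/4}\norm{g_\lambda}_{L^2L^{8/7}}^2 ,
\]
the second when $g=\sum_{\lambda\ge2}P_\lambda g_\lambda$. Pairing the Duhamel part of $u$ with such functions $g$ gives (b).
\end{proof}

\begin{proposition}[Quadrilinear estimate]\label{quad}
Let $|s|<3/4$, and let $(s_1,s_2,s_3,s_4)$ be a permutation of $(s,-s,-\frac12,-\frac12)$. Assume either that some $u_j$ has spatial spectrum in $\{|\xi|\ge4L\}$, or that $|J|\le1$ and $L=2$. Then
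\[
\Big|\int_J\int u_1u_2u_3u_4\,dxdt\Big|\les\prod_{j=1}^4\norm{u_j}_{S^{s_j}_L(J)} .
\]
The same holds if some factors are conjugated.
\end{proposition}

\begin{proof}
Decompose each $u_j$ dyadically. By symmetry we consider $\lambda_1\le\lambda_2\le\lambda_3\le\lambda_4$, and a nonzero term has $\lambda_4\le4\lambda_3$. Under the first assumption this forces $\lambda_3\ge L$. Under the second, the finitely many terms with $\lambda_3=1$ are bounded by Bernstein's inequality.

For the other terms, place the four factors in $L^\infty L^4$, $L^\infty L^2$, $L^2L^8$ and $L^2L^8$ respectively. Since $\sum s_j=-1$, we get the bound
\[
\Big(\frac{\lambda_1}{\lambda_2}\Big)^{\frac34-s_1}\Big(\frac{\lambda_2}{\lambda_4}\Big)^{\frac34-s_1-s_2}
\norm{u_1}_{L^\infty H^{s_1}}\norm{u_2}_{L^\infty H^{s_2}}
\prod_{j=3,4}\lambda_j^{s_j+\frac78}\norm{P_{\lambda_j}u_j}_{L^2L^8}.
\]
Both exponents in front are positive. We sum in $\lambda_1$ and $\lambda_2$, and then apply the Cauchy--Schwarz inequality in $\lambda_3\sim\lambda_4$.
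\end{proof}

It follows that for every $s>-3/4$,
\begin{equation}\label{tri}
\norm{u_1\bar u_2u_3}_{N^s(J)}\les_s\sum_{j=1}^3\norm{u_j}_{S^s(J)}\prod_{k\ne j}\norm{u_k}_{S^{-1/2}(J)},
\end{equation}
provided that $|J|\le1$ or that some $u_j$ has spatial spectrum in $\{|\xi|\ge8\}$. For $|s|<3/4$ this is Proposition \ref{quad}. For larger $s$, note that the frequency of the test function is at most four times the largest input frequency. We move $s$ derivatives onto that input and use the dyadic bound above with $s=0$.

\begin{proposition}[Local theory]\label{lwp}
For each $s\ge-1/2$ there is $\eps_1>0$ with the following property. If $\phi\in H^s$ and $\norm{\phi}_{H^{-1/2}}\le\eps_1$, then \eqref{nls} has a solution $u\in C([0,1];H^s)$ with data $\phi$, and $\norm{u}_{S^\sigma}\les\norm{\phi}_{H^\sigma}$ for $\sigma=-1/2$ and $\sigma=s$. Two such solutions satisfy
\begin{align*}
\norm{u-u'}_{S^{-1/2}}&\les\norm{\phi-\phi'}_{H^{-1/2}},\\
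\norm{u-u'}_{S^s}&\les(1+\norm{\phi}_{H^s}+\norm{\phi'}_{H^s})\norm{\phi-\phi'}_{H^s}.
\end{align*}
Moreover, for data of any size, solutions are unique in $C(J;H^{-1/2})\cap S^{-1/2}(J)$.
\end{proposition}

\begin{proof}
By Proposition \ref{linear} and \eqref{tri}, the Duhamel map is a contraction on a small ball of $C([0,1];H^{-1/2})\cap S^{-1/2}$. It preserves continuity in time because $P_{\le M}u\to u$ in this space. Applying \eqref{tri} at regularity $s$ to the iterates and to their differences gives the other estimates.

For uniqueness, restrict two solutions that agree at $t_0$ to $[t_0,t_0+\nu^{-4}]$ and rescale. Their $L^\infty H^{-1/2}$ norms tend to zero as $\nu\to\infty$, by \eqref{scale} and compactness of the orbits. The sum in \eqref{defS} becomes the tail $\lambda\ge2\nu$ of a convergent series. So for large $\nu$ both solutions lie in the small ball, and they coincide there.
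\end{proof}

Solutions in $H^4$ conserve mass, and $\norm{u^\nu}_{H^{-1/2}}\le\nu^{-1/2}\norm{u}_{L^2}$. Hence $H^4$ data give global solutions.

\section{Estimates on long time intervals}

In this section functions on $[0,T]$ are extended by zero to all times. Let $Q_n=\chi(D_t/n)P_{\le n}$, and let $\B_n$ be the space of functions in $L^\infty(\R;L^2)$ with space-time spectrum in $\{|\tau|\le n,\ |\xi|\le n\}$. Then $Q_n$ maps $L^\infty L^2$ into $\B_{6n/5}$, and it is the identity on $\B_n$.

With $J_k=[k,k+1]$, $k\in\Z$, define
\[
\norm{f}_{X_q}=\big\|\,\norm{f}_{L^2(J_k;L^8\cap L^\infty)}\big\|_{\ell^q_k},\qquad
\norm{f}_{Y_q}=\big\|\,\norm{f}_{L^{6/5}(J_k;L^{8/7})}\big\|_{\ell^q_k}.
\]
These norms decrease as $q$ increases. The operator $Q_n$ is convolution with a kernel whose $L^1$ norm does not depend on $n$, so it is uniformly bounded on $X_q$ and $L^\infty L^2$. From \eqref{interp} and H\"older's inequality,
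\begin{equation}\label{prod}
\norm{fgh}_{Y_q}\les\norm{f}_{X_{q_1}}\norm{g}_{X_{q_2}}^{2/3}\norm{g}_{L^\infty L^2}^{1/3}\norm{h}_{L^\infty L^2}
\quad\text{if}\quad\frac1q\le\frac1{q_1}+\frac2{3q_2}.
\end{equation}

\begin{lemma}\label{approx}
Let $v\in C([0,T];H^4)$ solve $iv_t+\omega(D)v=f+R$, with $f,R\in C([0,T];L^2)$. Let $n\ge16$, $2\le q\le\infty$ and $g\in\B_n\cap L^1L^2$. Then there is $b\in\B_n$ such that
\[
\norm{v-b}_{X_q}\les n^{-1/96}\big(\norm{v}_{L^\infty L^2}+\norm{R}_{N^0([0,T])}+\norm{f-g}_{Y_q}\big).
\]
The constant does not depend on $T$, $n$ or $q$.
\end{lemma}

\begin{proof}
Let $Gf(t)=-i\int_{-\infty}^tW(t-t')f(t')dt'$. For all $t\in\R$ we have $v=Gf+h$, where
\[
h=1_{t\ge0}W(t)v(0)-1_{t>T}W(t-T)v(T)+GR .
\]
Put $H=1-Q_{n/2}$ and $b=Q_{n/2}v+HGg$. Since $G$ is a convolution, $b\in\B_n$, and
\[
v-b=HG(f-g)+Hh .
\]
Let $\Lambda$ be the largest dyadic number with $16\Lambda^4\le n$. We split the spatial frequency at $\Lambda$.

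{\bf High frequencies.} Let $\lambda\ge2\Lambda$. By \eqref{disp} and Bernstein's inequality, $W(t)P_\lambda$ maps $L^{8/7}$ to $L^8\cap L^\infty$ with norm $O(\lambda^{21/8}\jb{\lambda^4t}^{-9/8})$. The sum over $k$ of the $L^{3/2}(J_k)$ norms of this function of $t$ is $O(\lambda^{21/8-8/3})=O(\lambda^{-1/24})$. Young's inequality, applied both in $t$ and in $k$, gives
\[
\norm{HP_{>\Lambda}G(f-g)}_{X_q}\les\Lambda^{-1/24}\norm{f-g}_{Y_q}.
\]
By Proposition \ref{linear}(b) and \eqref{emb},
\[
\norm{HP_{>\Lambda}h}_{X_2}\les\Lambda^{-1/2}\big(\norm{v}_{L^\infty L^2}+\norm{R}_{N^0}\big).
\]

{\bf Low frequencies.} The operator $HP_{\le\Lambda}G$ has symbol
\[
\frac{(1-\chi(2\tau/n))\,\chi(|\xi|/\Lambda)}{\omega(\xi)-\tau},
\]
and on its support $|\omega(\xi)|\le n/4\le|\tau|/2$. Write $(\omega-\tau)^{-1}=-\tau^{-1}+\omega\tau^{-1}(\omega-\tau)^{-1}$, and rescale $\tau$ by $n$ and $\xi$ by $\Lambda$. The first piece has a bounded and rapidly decreasing kernel. The second piece is integrable together with all its derivatives. So the kernel $\Gamma$ of $HP_{\le\Lambda}G$ satisfies
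\begin{equation}\label{kernel}
|\Gamma(t,x)|\les\Lambda^3\jb{nt}^{-2}\jb{\Lambda x}^{-4}.
\end{equation}
The preceding use of Young's inequality now gives
\[
\norm{\Gamma*(f-g)}_{X_q}\les\Lambda^{21/8}n^{-2/3}\norm{f-g}_{Y_q}\les\Lambda^{-1/24}\norm{f-g}_{Y_q}.
\]
The first two terms of $h$ contribute $i\Gamma(t)*v(0)-i\Gamma(t-T)*v(T)$. The $X_2$ norm of this is $O(\Lambda^{3/2}n^{-1/2}\norm{v}_{L^\infty L^2})$, and $\Lambda^{3/2}n^{-1/2}\sim\Lambda^{-1/2}$.

For $\Gamma*R$ we use duality. Let $\norm{\psi}_{L^2L^r}\le1$ with $r=1$ or $r=8/7$, and let $z$ be the image of $\psi$ under the adjoint convolution. Its spatial spectrum lies in $\{|\xi|\le6\Lambda/5\}$, so by \eqref{kernel}
\[
\norm{z}_{S^0}\les\norm{z}_{L^\infty L^2}+\Lambda^{7/8}\norm{z}_{L^2L^8}
\les\Lambda^{3/2}n^{-1/2}+\Lambda^{7/8+21/8}n^{-1}\les\Lambda^{-1/2}.
\]
Thus $\norm{\Gamma*R}_{X_2}\les\Lambda^{-1/2}\norm{R}_{N^0}$. The lemma follows because $X_2\subset X_q$ and $\Lambda\sim n^{1/4}$.
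\end{proof}

The next proposition is the main estimate of the paper.

\begin{proposition}[Long-time decomposition]\label{key}
There is $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, $K\ge2^{10}$ and $0<T\le e^K$. Let $v\in C([0,T];H^4)$ solve
\[
iv_t+\omega(D)v=F(v)+R_1+R_2,
\]
where $R_1,R_2\in C([0,T];L^2)$ and
\[
\norm{v}_{L^\infty L^2}\le\delta,\qquad\norm{R_1}_{L^2L^1}+\norm{R_2}_{N^0([0,T])}\le\delta .
\]
Then $b=Q_{K^3}v$ satisfies
\begin{equation}\label{keyest}
\norm{v-b}_{L^2(\R;L^\infty)}\les\delta,\qquad\norm{b}_{L^\infty L^2}\les\delta,\qquad\norm{b}_{L^\infty L^\infty}\les K^{3/2}\delta .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. Unit intervals.} Let $J\subset[0,T]$ have length at most one. By \eqref{emb},
\[
\norm{F(v)}_{N^0(J)}\les\norm{F(v)}_{L^2L^1}\le\delta^2\norm{v}_{L^2L^\infty}\les\delta^2\norm{v}_{S^0(J)}.
\]
Proposition \ref{linear} then gives $\norm{v}_{S^0(J)}\les\delta+\delta^2\norm{v}_{S^0(J)}$. The left side is finite because $v\in C(J;H^4)$. Hence
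\begin{equation}\label{unit}
\norm{v}_{X_\infty}\les\delta .
\end{equation}
The time kernel of $Q_{K^3}$ is $O(K^3\jb{K^3t}^{-2})$, so \eqref{unit} and the Cauchy--Schwarz inequality give the third bound in \eqref{keyest}. The second bound is immediate.

{\bf Step 2. The induction hypothesis.} For $0<n\le K^3$ put $q(n)=2K/n^{1/3}\ge2$. We claim that, with an absolute constant $C_1\ge1$,
\begin{equation}\label{claim}
E(n):=\inf_{b'\in\B_n}\norm{v-b'}_{X_{q(n)}}\le C_1\delta\qquad\text{for all real }n\in[1,K^3].
\end{equation}
Since $1-Q_n$ vanishes on $\B_n$, we have
\begin{equation}\label{tail}
\norm{v-Q_nv}_{X_{q(n)}}\les E(n).
\end{equation}
As $q(K^3)=2$, the claim implies the first bound in \eqref{keyest}.

For $n\le16$ we take $b'=0$. By \eqref{unit} and $T\le e^K$,
\begin{equation}\label{base}
\norm{v}_{X_{q(n)}}\le(T+2)^{1/q(n)}\norm{v}_{X_\infty}\les\delta .
\end{equation}
So we may fix $n\in(16,K^3]$ and assume \eqref{claim} on $[1,n-1]$.

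{\bf Step 3. Approximation of $F(v)$ in $\B_n$.} Let $h_j=(6/5)^j$. Put $v_j=Q_{h_j}v\in\B_{h_{j+1}}$ for $j\ge0$, and $v_{-1}=0$. Let $l$ be the largest integer with $3h_{l+1}\le n$. Then $l\les\log n$ and $n<4.32\,h_l$. By \eqref{tail}, and by \eqref{base} when $j=0$,
\begin{equation}\label{pieces}
\norm{v-v_l}_{X_{q(h_l)}}\les C_1\delta,\qquad
\norm{v_j-v_{j-1}}_{X_{q(h_{j-1})}}\les C_1\delta\quad(0\le j\le l).
\end{equation}
Also $\norm{v_j}_{L^\infty L^2}\les\delta$ for every $j$. We expand $F$ around $v_l$ and telescope the coefficients of the linear part:
\[
F(v)=F(v_l)+\sum_{j=0}^lA_j[v-v_l]+\mathcal E,\qquad|\mathcal E|\les|v-v_l|^2(|v|+|v_l|),
\]
where
\[
A_j[z]=2\kappa\big(|v_j|^2-|v_{j-1}|^2\big)z+\kappa\big(v_j^2-v_{j-1}^2\big)\bar z .
\]
We treat the three terms in turn.

The term $F(v_l)$ lies in $\B_{3h_{l+1}}\subset\B_n$.

For $\mathcal E$, note that $4.32<(5/3)^3$. Hence $n^{1/3}\le(1+\frac23)h_l^{1/3}$, and \eqref{prod} applies with $q=q(n)$ and $q_1=q_2=q(h_l)$. It gives
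\[
\norm{\mathcal E}_{Y_{q(n)}}\les C_1^{5/3}\delta^3 .
\]

For the linear terms, put $n_j=n-2h_{j+1}$, so that $h_{l+1}\le n_j\le n-1$. By the induction hypothesis there is $b_j\in\B_{n_j}$ with $\norm{v-b_j}_{X_{q(n_j)}}\le2C_1\delta$. The coefficients of $A_j$ lie in $\B_{2h_{j+1}}$, and $b_j-v_l\in\B_{n_j}$. Therefore $A_j[b_j-v_l]\in\B_n$. What remains of $A_j[v-v_l]$ is $A_j[v-b_j]$, and
\[
|A_j[v-b_j]|\les|v-b_j|\,|v_j-v_{j-1}|\,(|v_j|+|v_{j-1}|).
\]
The function $x\mapsto(x+2h_{j+1})^{1/3}-x^{1/3}$ is decreasing, and $n_j\ge h_{j+1}$. Thus
\[
n^{1/3}-n_j^{1/3}\le(3^{1/3}-1)h_{j+1}^{1/3}\le\tfrac12h_{j+1}^{1/3}\le\tfrac23h_{j-1}^{1/3}.
\]
So \eqref{prod} applies with $q=q(n)$, $q_1=q(n_j)$ and $q_2=q(h_{j-1})$. With \eqref{pieces} it gives
\[
\norm{A_j[v-b_j]}_{Y_{q(n)}}\les C_1^{5/3}\delta^3 .
\]

In summary, the function $g=F(v_l)+\sum_{j=0}^lA_j[b_j-v_l]$ belongs to $\B_n$ and
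\[
\norm{F(v)-g}_{Y_{q(n)}}\les C_1^{5/3}\delta^3\log n .
\]
It also belongs to $L^1L^2$, because each $v_j$ decreases rapidly in time with values in $L^2\cap L^\infty$.

{\bf Step 4. Closing the induction.} Apply Lemma \ref{approx} with this $g$, with $f=F(v)+P_1R_1$ and with $R=P_{>1}R_1+R_2$. Bernstein's inequality gives $\norm{P_1R_1}_{Y_2}\les\delta$, and \eqref{emb} gives $\norm{R}_{N^0}\les\delta$. Hence, with absolute constants $C$ and $C'$,
\[
E(n)\le Cn^{-1/96}\big(\delta+C_1^{5/3}\delta^3\log n\big)\le C'\big(\delta+C_1^{5/3}\delta^3\big).
\]
Choose $C_1\ge2C'$ large enough for \eqref{base}, and then $\delta_0$ with $C_1^{5/3}\delta_0^2\le1$. This proves \eqref{claim}.
\end{proof}

\section{G.W.P. of the fourth-order NLS on $\R^3$}

Let $I_K$ be the Fourier multiplier with symbol $\min\{1,(K/|\xi|)^{2/3}\}$.

\begin{proposition}[Almost conservation]\label{acl}
There is $\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$ and $K\ge2^{10}$, and let $\phi\in H^4$ satisfy
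\begin{equation}\label{hyp}
\norm{\phi}_{H^{-1/2}}\le\eps,\qquad\norm{I_K\phi}_{L^2}\le\eps .
\end{equation}
Then the solution $u$ with data $\phi$ satisfies
\[
\sup_{0\le t\le e^K}\norm{u(t)}_{H^s}\les\eps+\norm{\phi}_{H^s},\qquad-1/2\le s\le0 .
\]
\end{proposition}

\begin{proof}
{\bf Step 1. The high frequency part.} On $[0,e^K]$ we solve
\[
iw_t+\omega(D)w=P_{>K}F(w),\qquad w(0)=P_{>K}\phi,
\]
among functions with spatial spectrum in $\{|\xi|\ge K\}$. For such functions \eqref{tri} holds on intervals of any length. As in Proposition \ref{lwp}, we obtain a solution $w\in C([0,e^K];H^4)$ with
\begin{equation}\label{wS}
\norm{w}_{S^s}\les\norm{P_{>K}\phi}_{H^s},\qquad-2/3\le s\le0 .
\end{equation}
By \eqref{hyp} the right side is at most $\eps$ for $s=-1/2$, and at most $K^{-2/3}\eps$ for $s=-2/3$. Therefore
\begin{equation}\label{env}
\lambda^{-1/2}\norm{P_\lambda w}_{L^\infty L^2}+\lambda^{3/8}\norm{P_\lambda w}_{L^2L^8}\les\eps\min\{1,(\lambda/K^4)^{1/6}\}.
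\end{equation}
Put $L=K^4$, $w'=P_{\le4L}w$ and $w''=w-w'$. We sum \eqref{env} in $\lambda$, using Bernstein's inequality for $w'$ and \eqref{interp} for $w$. This gives
\begin{equation}\label{wbd}
\norm{w'}_{L^2L^\infty}\les\eps,\qquad\norm{w}_{L^3L^4}\les\eps K^{-1/3}.
\end{equation}
In particular
\begin{equation}\label{Fw}
\norm{F(w)}_{L^1L^{4/3}}\les\eps^3K^{-1},\qquad\norm{P_{\le K}F(w)}_{L^1L^2}\les\eps^3 .
\end{equation}

{\bf Step 2. The equation for the remainder.} The function $v=u-w$ has data $P_{\le K}\phi$, of $L^2$ norm at most $2\eps$. It solves $iv_t+\omega(D)v=F(v)+R_1+R_2$, where
\begin{align*}
R_1&=\kappa\big(2|v|^2w'+v^2\overline{w'}\big),\\
R_2&=\kappa\big(2|v|^2w''+v^2\overline{w''}+2|w|^2v+w^2\bar v\big)+P_{\le K}F(w).
\end{align*}
Let $\delta=4\eps$. The norm $\norm{v}_{S^0_L([0,T])}$ is continuous in $T$, and at $T=0$ it is at most $2\eps$. By \eqref{wS} and a continuity argument, it suffices to prove, for $0<T\le e^K$, that
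\begin{equation}\label{boot}
\norm{v}_{S^0_L([0,T])}\le\delta\quad\Longrightarrow\quad\norm{v}_{S^0_L([0,T])}\le2\eps+C\delta^2 .
\end{equation}

Assume the left side of \eqref{boot}. We claim that for $0\le t\le T$ and every $z$,
\begin{equation}\label{R}
\norm{R_1}_{L^2L^1}\les\delta^3,\qquad\Big|\int_0^t\int R_2\bar z\Big|\les\delta^3\norm{z}_{S^0_L([0,T])}.
\end{equation}
The first bound follows from \eqref{wbd}. For the second, write $w=w'+w''$ in the terms of $R_2$ that are quadratic in $w$.
\begin{itemize}
\item The terms with two factors $w'$, and the term $P_{\le K}F(w)$, are $O(\delta^3)$ in $L^1L^2$ by \eqref{wbd} and \eqref{Fw}.
\item Every other term contains a factor $w''$, whose spatial spectrum lies in $\{|\xi|\ge4L\}$, and a factor $v$. We apply Proposition \ref{quad} with $z$ and that factor $v$ in $S^0_L$, and the other two factors in $S^{-1/2}_L$.
\end{itemize}
This proves \eqref{R}.

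For small $\eps_0$, Proposition \ref{key} now applies. With $b=Q_{K^3}v$ it gives
\begin{equation}\label{split}
\norm{F(v)-F(b)}_{L^2L^1}\les\delta^3,\qquad\norm{F(b)}_{L^\infty L^1}\les K^{3/2}\delta^3,\qquad F(b)\in\B_{4K^3}.
\end{equation}

{\bf Step 3. Frequencies above $L$.} The projection $P_{>L/4}$ annihilates both $v(0)$ and $F(b)$. By Proposition \ref{linear}, \eqref{emb}, \eqref{R} and \eqref{split},
\[
\norm{P_{>L/4}v}_{S^0}\les\norm{F(v)-F(b)}_{L^2L^1}+\norm{R_1}_{L^2L^1}+\norm{R_2}_{N^0}\les\delta^3 .
\]
Since $P_\lambda P_{>L/4}=P_\lambda$ for $\lambda\ge L$, the sum in the definition of $\norm{v}_{S^0_L}$ contributes $O(\delta^3)$.

{\bf Step 4. The mass.} From the equation for $v$,
\[
\frac{d}{dt}\norm{v}_{L^2}^2=2\,{\rm Im}\int R_2\bar v\,dx-2\,{\rm Im}\int F(v)\overline{w'}\,dx .
\]
The time integral of the first term is $O(\delta^4)$ by \eqref{R}. In the second term we may replace $F(v)$ by $F(b)$ at a cost $O(\delta^4)$, by \eqref{wbd} and \eqref{split}. It remains to estimate $\int_0^t\int F(b)\overline{w'}$, and we do this by integrating by parts in time.

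For $\lambda\ge K$ let $p_\lambda$ be the symbol of $P_\lambda$. On the support of $\chi(\tau/4K^3)p_\lambda(\xi)$ we have $|\tau|\le5K^3$ and $\omega(\xi)\ge\lambda^4/32\ge10K^3$. Hence
\[
m_\lambda(\tau,\xi)=\frac{\chi(\tau/4K^3)\,p_\lambda(\xi)}{\omega(\xi)-\tau}
\]
is $\lambda^{-4}$ times a bump function adapted to $\{|\tau|\les K^3,\ |\xi|\sim\lambda\}$. Its kernel has $L^1L^r$ norm $O(\lambda^{-1-3/r})$. Put $\psi=\sum_{\lambda\ge K}m_\lambda(D_t,D)F(b)$. By \eqref{split},
\[
i\psi_t+\omega(D)\psi=P_{>K/2}F(b),
\]
and
\[
\norm{\psi}_{L^\infty L^4}+\norm{\psi}_{L^\infty H^{1/2}}\les(K^{-7/4}+K^{-2})K^{3/2}\delta^3\les\delta^3 .
\]
Now $P_{>K/2}w'=w'$ and $iw'_t+\omega(D)w'=P_{\le4L}P_{>K}F(w)$. Therefore
\[
\int_0^t\int F(b)\overline{w'}=i\Big[\int\psi\overline{w'}\,dx\Big]_0^t+\int_0^t\int\psi\,\overline{P_{\le4L}P_{>K}F(w)} .
\]
Both terms are $O(\delta^4)$, by \eqref{wS} with $s=-1/2$ and by \eqref{Fw}. Thus $\norm{v(t)}_{L^2}^2\le4\eps^2+C\delta^4$. Together with Step 3 this proves \eqref{boot}.
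\end{proof}

\begin{proof}[Proof of Theorem \ref{gwp}]
Since $\overline{u(-t)}$ solves the same equation, we consider $t\ge0$. Fix $\gamma\in\R$, $u_0\in H^s$ and $T_0>0$. Choose $\eps\le\eps_0$ so small that, for $H^{-1/2}$, the bound in Proposition \ref{acl} is below the threshold $\eps_1$ of Proposition \ref{lwp}.

We first choose the scaling. For $j\ge0$ put
\[
a_j=2^{-j}\int\min\{1,(2^j/|\xi|)^{4/3}\}\,|\widehat{u_0}(\xi)|^2d\xi .
\]
Summing under the integral gives $\sum_ja_j\les\norm{u_0}_{H^{-1/2}}^2$. Hence $ja_j\to0$ along a subsequence. For $j$ in this subsequence, take $K$ dyadic with $4j\le K<8j$, and set $\nu=2^j/K$ and $\phi=u_0^\nu$. Then $\nu\to\infty$ and
\[
\norm{I_K\phi}_{L^2}^2=Ka_j\to0,\qquad\norm{\phi}_{H^{-1/2}}\to0 .
\]
We may therefore fix $j$ so that \eqref{hyp} holds with strict inequalities, and
\[
K\ge2^{10},\qquad|\gamma|\nu^{-2}\le1/10,\qquad\nu^4T_0\le2^{4j}\le e^K .
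\]

The data $P_{\le M}\phi$ lie in $H^4$ and satisfy \eqref{hyp}. By Proposition \ref{acl}, their solutions have $H^{-1/2}$ norm at most $\eps_1$ throughout $[0,e^K]$. So Proposition \ref{lwp} applies on each of the finitely many unit intervals that we need. It shows that these solutions converge in $C([0,e^K];H^s)\cap S^s$ as $M\to\infty$. The limit is a solution with data $\phi$. Undoing the scaling gives a solution on $[0,T_0]$, and uniqueness was proved in Proposition \ref{lwp}.

The strict form of \eqref{hyp} is an open condition in $H^{-1/2}$. So the same $K$ and $\nu$ work for all data near $u_0$, and the same iteration gives Lipschitz dependence.

Finally, $\norm{P_1f}_{\dot H^{-1/2}}\les\norm{f}_{L^{4/3}}$ by the Hausdorff--Young inequality, and $F(u)\in L^1_{\rm loc}L^{4/3}$. So the Duhamel term is continuous in $\dot H^{-1/2}$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
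By approximation we may assume that $u_0$ lies in every Sobolev space. We bound $u$ on $[0,T_0]$. In this proof constants may depend on $s$, $\gamma$ and the bound for $\norm{u_0}_{H^s}$.

{\bf Case 1.} $-1/2<s\le0$. For $\phi=u_0^\nu$ we have, by \eqref{scale},
\[
\norm{\phi}_{H^s}^2\les\nu^{-1-2s},\qquad\norm{I_K\phi}_{L^2}^2\les K^{-2s}\nu^{-1-2s}.
\]
So \eqref{hyp} holds with $\nu\sim K^{-2s/(1+2s)}$, if the implied constant is large. We can then arrange $\nu^4T_0\le e^K$ with $K\sim\log(2+T_0)$. By Proposition \ref{acl} and \eqref{scale}, for $0\le t\le T_0$,
\[
\norm{u(t)}_{H^s}\le\nu^{1/2}\norm{u^\nu(\nu^4t)}_{H^s}\les\nu^{1/2}\sim K^{|s|/(1+2s)} .
\]

{\bf Case 2.} $s>0$. After one fixed rescaling we have $|\gamma|\le1/10$, and the conserved norm $\norm{u}_{L^2}$ is at most $\delta_0$. Apply Proposition \ref{key} to $u$ with $R_1=R_2=0$ and $K\sim\log(2+T_0)$. Put
\[
M=16K^3,\qquad y_\lambda=\norm{P_{>\lambda}u}_{L^2([0,T_0];L^\infty)} .
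\]
For $\lambda\ge M/8$ the projection $P_{>\lambda}$ annihilates $Q_{K^3}u$, so $y_\lambda\les1$.

For $\lambda\ge M$ we have $P_\lambda F(P_{\le\lambda/8}u)=0$, and hence $\norm{P_\lambda F(u)}_{L^2L^1}\les y_{\lambda/8}$. By Proposition \ref{linear} and \eqref{emb},
\[
z_\lambda:=\norm{P_\lambda u}_{L^\infty L^2}+\lambda^{1/2}\norm{P_\lambda u}_{L^2L^\infty}\les\norm{P_\lambda u_0}_{L^2}+\lambda^{-1/2}y_{\lambda/8}.
\]
Let $Z^2=\sum_{\lambda\ge M}\lambda^{2s}z_\lambda^2$, which is finite. We use $y_\lambda\le\sum_{\lambda'>\lambda}(\lambda')^{-1/2}z_{\lambda'}$ for $\lambda\ge M/2$, and $y_\lambda\les1$ for $\lambda=M/8$ and $\lambda=M/4$. This gives
\[
Z\les1+M^{-1}Z+M^{s-1/2}.
\]
Taking $K$ large, we get $Z\les M^s$. The frequencies below $M$ contribute $O(M^s)$ by conservation of mass. Thus $\norm{u(t)}_{H^s}\les K^{3s}$ on $[0,T_0]$.
\end{proof}

\section{Ill-posedness below $H^{-1/2}$}

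For completeness we check, by the standard argument of Bourgain \cite{Bo97}, that a smooth flow cannot exist below the range of Theorem \ref{gwp}.

\begin{theorem}
Let $s<-1/2$ and $T>0$. The solution map of \eqref{nls} does not extend to a $C^3$ map from a neighborhood of zero in $H^s$ to $C([0,T];H^s)$.
\end{theorem}

\begin{proof}
If it did, the cubic Picard term
\[
A(\phi)(t)=-i\int_0^tW(t-t')F(W(t')\phi)\,dt'
\]
would satisfy $\sup_{0\le t\le T}\norm{A(\phi)(t)}_{H^s}\les\norm{\phi}_{H^s}^3$ for all $\phi\in H^4$.

Let $N$ be large and $|\xi_0|=N$, and let $\widehat\phi$ be the indicator function of the ball $B(\xi_0,N/10)$. Then $\norm{\phi}_{H^s}\sim N^{s+3/2}$. Take $t=cN^{-4}$ with $c$ small. For $0\le t'\le t$ and $\xi_1,\xi_2,\xi_3$ in this ball, the phase
\[
t'\big(\omega(\xi_1)-\omega(\xi_2)+\omega(\xi_3)-\omega(\xi_1-\xi_2+\xi_3)\big)
\]
has absolute value at most one, so there is no cancellation in the integral. For $\xi\in B(\xi_0,N/30)$, the set of pairs $(\xi_1,\xi_2)$ that contribute has measure $\gtrsim N^6$. Hence $|\widehat{A(\phi)}(t,\xi)|\gtrsim N^2$ on this ball, and $\norm{A(\phi)(t)}_{H^s}\gtrsim N^{s+7/2}$. We would get $N^{-1-2s}\les1$, which fails as $N\to\infty$.
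\end{proof}

\end{document}
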